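# Absolutely continuous spectrum for slowly decaying random potentials on $\mathbb Z^d$, $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In one dimension, a random potential $|x|^{-\alpha}\omega_x$ with $\alpha<1/2$ produces localization. We prove that in every dimension $d\ge2$, and for every $\alpha\in(0,1/2)$, absolutely continuous spectrum fills the whole free band. Decay like a power of $\log|x|$ is enough. For the Anderson model at weak coupling $\lambda$, the same argument gives a local law and quantum diffusion up to the scale $\exp(\lambda^{-c})$. In particular, the localization length in two dimensions is at least $\exp(\lambda^{-c})$.

## 1. Introduction

Let $H_0$ be the adjacency operator of $\mathbb Z^d$, with symbol $h(k)=2\sum_j\cos k_j$. Let $\omega_x$ be i.i.d. real random variables with mean $0$, variance $1$, and $\mathbb Ee^{t|\omega_0|}<\infty$ for some $t>0$. Bernoulli, uniform and Gaussian laws are all allowed.

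### Previous results

**Decaying potentials.** For $H_0+\lambda|x|^{-\alpha}\omega_x$ in $d=1$, the spectrum in the band is absolutely continuous (a.c.) if $\alpha>1/2$ and pure point if $\alpha<1/2$ [Si, KLS]. Bourget, Moreno Flores and Taarabt proved the same for Dirac operators [BMT]. As they recall, such models were introduced to understand how a.c. spectrum survives disorder.

In higher dimensions, a.c. spectrum is known for fast decay [Kr], and Bourgain reached $\alpha>1/2$ on $\mathbb Z^2$ [B1]. Below $1/2$, an extended state at the band edge was constructed for a renormalized operator in $d\ge5$. This was done for $\alpha>1/3$ in [B2] and for $\alpha>1/4$ in [LSZ]. Bourgain also outlined a proof that dynamical localization fails for all $\alpha>0$; see [LSZ]. To my knowledge, no a.c. spectrum was known for any $\alpha\in(0,1/2)$ in any dimension. In this range the mean free path $|x|^{2\alpha}$ is much shorter than $|x|$, so the particle has to escape by diffusion.

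**Stationary potentials.** Quantum diffusion slightly beyond the time $\lambda^{-2}$ was proved in [ESY]. The best time scale is $\lambda^{-2-\kappa_d}$, due to Black, Drogin and Hernández for Gaussian disorder [BDH]. Here $\kappa_2=2/13$, $\kappa_3=2/9$, and $\kappa_d=1/2$ for $d>12$. Their lower bound for the localization length in $d=2$ is $\lambda^{-2-1/13+o(1)}$. Exponential lower bounds are known for two-dimensional band matrices [LY].

Two recent preprints treat the uniform law. For $d\ge3$ and weak coupling, [O1] obtains a.c. spectrum in a small interval near the band edge. For $d=2$, [O2] obtains pure point spectrum at every coupling.

### New results

From now on $d\ge2$.

**Theorem 1.** There is $\beta_d<\infty$ with the following property. Let $\lambda>0$ be arbitrary, and let
$$\sigma(R)=\lambda(1+R)^{-\alpha},\ \ 0<\alpha<\tfrac12,\qquad\text{or}\qquad \sigma(R)=\lambda(\log(2+R))^{-\beta},\ \ \beta>\beta_d .$$
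Almost surely, $H=H_0+\sigma(|x|)\omega_x$ has essential spectrum $[-2d,2d]$, and its a.c. part has infinite multiplicity at almost every energy in $[-2d,2d]$. If $\omega_0$ has a density, the spectrum in $[-2d,2d]$ is almost surely purely absolutely continuous.

Together with [O2], this places the critical decay exponent in two dimensions at $0$, rather than $1/2$.

Let $M_z(x)=(H_0-z)^{-1}(x,0)$ and $m=m(E)=M_{E+i0}(0)$. Let $S_E$ be surface measure on $\{h=E\}$ divided by $(2\pi)^d|\nabla h|$. Fix a compact interval $I\subset(-2d,2d)$ disjoint from $\{0\}\cup(2d+4\mathbb Z)$.

**Theorem 2.** There is $c_0=c_0(d)>0$ such that the following holds for all sufficiently small $\lambda$. Put $L=\exp(\lambda^{-c_0})$ and $G(z)=(H_0+\lambda\omega-z)^{-1}$. With probability at least $1-1/L$,
$$|G_{xy}(E+i\eta)-M_{E+i0}(x-y)|\le\lambda^{c_0}\qquad\text{for all }E\in I,\ \ L^{-1}\le\eta\le\lambda^2,\ \ |x|,|y|\le L .$$
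On this event, every normalized eigenfunction with eigenvalue in $I$ satisfies $|\psi(x)|^2\le C/L$ for $|x|\le L$.

**Theorem 3.** In the setting of Theorem 2, let $\lambda\to0$ with $\eta\ge L^{-1}$ and $\eta/\lambda^2\to0$. Then for $E\in I$ and $\zeta\in\mathbb R^d$,
$$\eta\sum_xe^{i\lambda\sqrt\eta\,\zeta\cdot x}\,\mathbb E|G_{0x}(E+i\eta)|^2\longrightarrow\frac{\operatorname{Im}m}{1+D|\zeta|^2},\qquad D=\frac{\pi\int|\partial_1h|^2\,dS_E}{4(\operatorname{Im}m)^2}.$$

Up to normalization, the limit is the characteristic function of Brownian motion at an exponential time. Theorem 3 is therefore quantum diffusion, averaged over time and disorder, for times up to $\exp(\lambda^{-c_0})$.

We do not treat the borderline $\alpha=1/2$, and our exponents $\beta_d$ and $c_0$ are not optimal.

### Method and credit

We replace the potential by an absorbing one and reveal the true values in random order, retuning the absorbers from time to time. We follow three quantities: the entrywise square of the resolvent, its row fourth moments, and the inverse Laplacian of the network with conductances proportional to $|G_{ab}|^2$. This scheme and these three controls appear in [O1]. Fourth moments are also central in [BDH], and the network is that of Büttiker's probes [Bü]. We use no theorem from these papers.

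Our argument rests on an exact formula for the change in the Dirichlet form when one site is revealed completely (Lemma 5). It leads to a comparison theorem (Proposition 8) that needs neither stationarity, nor a density, nor $d\ge3$. For Theorem 1 we apply it to successive shells, from the outside in.

Constants $C,c>0$ depend only on $d$, $I$ and the parameter $\kappa$ of Section 4. In Section 6 they may also depend on $\sigma$ and on the law of $\omega_0$. We write $B(x,R)$ for balls and $B_R=B(0,R)$.

## 2. Resolvent preliminaries

Let $G=(H_0+W-z)^{-1}$, where $\eta=\operatorname{Im}z\in(0,1]$ and the potential $W$ is either real, or bounded with $\operatorname{Im}W\le0$. Conjugation by $e^{c\eta|\cdot-a|}$ changes $H_0$ by an operator of norm at most $\eta/2$. This gives the Combes–Thomas bound
$$\|e^{c\eta|\cdot-a|}G\delta_a\|\le2\|G\delta_a\|\le2/\eta.\tag{2.1}$$
If $W'=W$ on $B(a,R)$, commuting $H_0$ with the indicator of that ball gives
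$$\|(G-G')\delta_a\|\le C\eta^{-2}e^{-c\eta R}.\tag{2.2}$$

**Lemma 4.** There is $\nu_0=\nu_0(d)>0$ such that the following holds when $z,z'$ have real parts in a small neighbourhood of $I$ and imaginary parts in $(0,1]$. Put $\gamma=\operatorname{Im}z$.

(a) $|M_z(x)|\le C(1+|x|)^{-\nu_0}$ and $|M_z(x)-M_{z'}(x)|\le C|z-z'|^{\nu_0}$.

(b) $\gamma\int|h(k)-z|^{-1}|h(k+\xi)-z|^{-1}dk\le C(1+|\xi|/\gamma)^{-\nu_0}$ for $\xi\in[-\pi,\pi]^d$.

(c) Convolution with $\gamma M_z(x)^2$ has norm at most $C\gamma^{\nu_0}$ on $\ell^2$.

*Proof.* Let $F=\sum_j(a_j\cos k_j+b_j\sin k_j)$ have a real unit coefficient vector. We first show that, for $E$ near $I$,
$$S_E\{|F|\le\tau\}\le C\tau^{\nu_1},\qquad \nu_1=\nu_1(d)>0.\tag{2.3}$$
Since $E$ is a regular value of $h$, by symmetry it suffices to treat the part of the surface where $|\sin k_1|\ge c$. Write $k=(k_1,k')$. There $dS_E\le C\,dk'$ and $\cos k_1=q(k'):=E/2-\sum_{j\ge2}\cos k_j$, so $F=b_1\sin k_1+F_1(k')$. Thus $|F|\le\tau$ implies $|Q|\le C\tau$, where $Q=F_1^2-b_1^2(1-q^2)$.

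The trigonometric polynomial $Q$ has degree at most two and is not identically zero. If $b_1\ne0$, this holds because $\max|q|>1$. If $b_1=0$, note that $F_1$ has constant term $a_1E/2$, so $F_1\equiv0$ would force $a_1=0$ and then $F=0$. By compactness, $\|Q\|_\infty\ge c$. The Remez sublevel inequality for trigonometric polynomials of bounded degree now gives (2.3).

(a) Let $n_x(E)=\int e^{ik\cdot x}dS_E$, and take a unit vector $v\perp x$. The tangential gradient of $k\cdot x$ has length at least $c|x||v\cdot\nabla h|$. Cut out $\{|v\cdot\nabla h|\le\tau\}$ smoothly and integrate by parts once on the rest. By (2.3),
$$|n_x|\le C\tau^{\nu_1}+C|x|^{-1}\tau^{-2}.$$
Take $\tau=|x|^{-1/3}$ and interpolate with $|n_x'|\le C(1+|x|)$. For small $\nu_0$, the $C^{\nu_0}$ norm of $n_x$ near $I$ is then at most $C(1+|x|)^{-\nu_0}$.

Now split $M_z$ with a smooth energy cutoff $\chi$ equal to one near $I$. One part is the Cauchy transform of $\chi n_x$, to which Privalov's theorem applies. The other is a Fourier coefficient of a function smooth in $k$ and $z$. This proves (a).

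(b) The measure $\mu=\gamma|h-z|^{-2}dk$ has bounded mass, so we may assume $\tau:=(\gamma/|\xi|)^{1/2}\le1$. By (2.3) and the coarea formula, the set where $|h(k+\xi)-h(k)|\le\tau|\xi|$ has $\mu$-measure at most $C\tau^{\nu_1}+C\gamma$. Off this set, one of the two denominators exceeds $\gamma/(2\tau)$. Also $\mu\{|h-z|>\gamma/(2\tau)\}\le C\tau$. Apply Cauchy–Schwarz on each region.

(c) Up to a constant, the multiplier is $\gamma\int(h(k)-z)^{-1}(h(k+\xi)-z)^{-1}dk$. For $|\xi|\ge\xi_0$, use (b). For $|\xi|<\xi_0$ with $\xi_0$ small, deform $k$ to $k-i\tau\nabla h(k)$, $0\le\tau\le\tau_0$. Near $\{h=\operatorname{Re}z\}$, both denominators have imaginary part at most $-\gamma-c\tau$. Elsewhere their real parts stay away from zero. So the multiplier is $O(\gamma)$. ∎

Note that $\operatorname{Im}m=\pi n_0(E)\ge c$ on $I$.

## 3. The network of a resolvent

Fix $z=E+i\eta$ and a bounded $W$ with $\operatorname{Im}W\le0$. Attach two *channels* to each site $x$. The channel $(x,0)$ has weight $\Gamma_{(x,0)}=\eta$. The channel $(x,1)$, which we identify with $x$, has weight $\Gamma_x=-\operatorname{Im}W_x$. Put $\gamma_x=\eta+\Gamma_x$. For channels $a,b$, expressions such as $G_{ab}$ and $|a-b|$ refer to their sites.

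Let $J$ map the basis vector of a channel $a$ to $\Gamma_a^{1/2}$ times the basis vector of its site, and put $Y=J^*GJ$. Since $G=G^\top$ and $G-G^*=2iG^*\gamma G=2iG\gamma G^*$, we have
$$S:=1+2iY\text{ is unitary and symmetric},\qquad\|Y\|\le1,\qquad\sum_b\Gamma_b|G_{ab}|^2=\operatorname{Im}G_{aa}.\tag{3.1}$$

Define conductances $c_{ab}=\Gamma_a\Gamma_b|G_{ab}|^2$, and put $\pi_a=\sum_bc_{ab}=\Gamma_a\operatorname{Im}G_{aa}$. The Dirichlet form is
$$\mathcal E(u)=\tfrac12\sum_{a,b}c_{ab}(u_a-u_b)^2=\tfrac12\|[u,Y]\|_{HS}^2 .$$

A *state* is a pair $(W,U)$, where $U$ is a finite set of channels of positive weight, called *open*. Functions in $\mathbb R^U$ are extended by zero. The form $\mathcal E$ is positive definite on $\mathbb R^U$. Indeed, a function of zero energy depends only on the site and commutes with $G$, hence with $H_0$, so it is constant. The inverse form is
$$\mathcal G(f)=\max_{u\in\mathbb R^U}\big(2\langle f,u\rangle-\mathcal E(u)\big),\qquad f\in\mathbb R^U .$$

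For a site $x\in U$, put $\mu_x(a)=\Gamma_a|G_{ax}|^2$. Let $\bar u_x$ be the $\mu_x$-weighted mean of $u$ over all channels $a\ne x$. Define the vector $\psi_x(u)$ by
$$\psi_x(u)_a=\Gamma_a^{1/2}G_{ax}(u_a-\bar u_x)\quad(a\ne x),\qquad\psi_x(u)_x=0 .$$
The mean minimizes the quadratic deviation, so
$$\sum_{x\in U}\Gamma_x\|\psi_x(u)\|^2\le\sum_{x,a}c_{xa}(u_a-u_x)^2\le2\mathcal E(u).\tag{3.2}$$

**Lemma 5 (revealing a site).** Replace $W_x$ by a real number $V_x$ and remove $x$ from $U$. Denote the new objects by primes. Then
$$G'_{ab}=G_{ab}-tG_{ax}G_{xb},\qquad t=\frac{V_x-W_x}{1+(V_x-W_x)G_{xx}}.\tag{3.3}$$
Let $T$ be the self-adjoint operator on $(\mathbb R^U,\mathcal E)$ defined by
$$\mathcal E(v,Tu)=\operatorname{Re}\big(it\,\psi_x(v)^\top S^*\psi_x(u)\big).$$
Let $u_f$ be the maximizer defining $\mathcal G(f)$. If $\|T\|<1$ and $f_x=0$, then
$$\mathcal G'(f)=\mathcal E\big(u_f,(1+T)^{-1}u_f\big).$$

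*Proof.* Equation (3.3) is the rank-one formula. The $\mathcal E$-orthogonal complement of $\delta_x$ is $\mathcal H=\{u:u_x=\bar u_x\}$, and restriction identifies $\mathcal H$ with $\mathbb R^{U\setminus x}$. For $u\in\mathcal H$, put $\tilde u=u-u_x$ and $\psi=\psi_x(u)$. Using (3.1) for both potentials, and $\tilde u_x=0$, we get
$$\begin{aligned}\mathcal E'(u)-\mathcal E(u)&=\sum_a(\pi'_a-\pi_a)\tilde u_a^2-\sum_{a,b}(c'_{ab}-c_{ab})\tilde u_a\tilde u_b\\&=-\operatorname{Im}(t\psi^\top\psi)+2\operatorname{Re}(t\psi^\top Y^*\psi)-|t|^2\Big(\sum_a\mu_x(a)\tilde u_a\Big)^2 .\end{aligned}$$
The sums converge absolutely by (2.1). The last term vanishes because $u\in\mathcal H$. Since $iS^*=i+2Y^*$, we obtain $\mathcal E'(u)=\mathcal E(u,(1+T)u)$.

Finally, $T\delta_x=0$, so $T$ preserves $\mathcal H$. Also $u_f\in\mathcal H$ when $f_x=0$. Maximizing over $\mathcal H$ gives the formula. ∎

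**Lemma 6 (changing the absorbers).** Let $W'=W+w$, where $|w_x|\le\zeta\Gamma_x$ and $\zeta\le1/4$. Then $\mathcal G'=(1+O(\zeta))\mathcal G$ as forms. If $\operatorname{Im}G_{aa},\operatorname{Im}G_{bb}\le C$, then
$$G'_{ab}-G_{ab}=-(GwG)_{ab}+O(\zeta^2)=O(\zeta),\qquad\|\gamma^{1/2}(G'-G)\delta_a\|\le C\zeta.$$

*Proof.* Write $w=JDJ^*$ with $D$ diagonal and $\|D\|\le\zeta$. Then
$$G'=G-GJD(1+YD)^{-1}J^*G,$$
and (3.1) gives the resolvent bounds. Moreover,
$$[u,J^*G'J]=(1+YD)^{-1}[u,Y](1+DY)^{-1}.$$
Since $\Gamma'=(1+O(\zeta))\Gamma$, it follows that $\mathcal E'=(1+O(\zeta))\mathcal E$. ∎

## 4. The reference network

Fix $\kappa\in(0,1]$ and a radius $N$. Let $s:\mathbb R^d\to(0,s_*]$, with $s_*$ sufficiently small, and put $\ell=1/s$. In the applications, $s_x$ is the variance of the potential. Call $s$ *admissible* if $\ell^{1+\kappa}$ is $1$-Lipschitz, $\ell\le N$, and
$$\int_{B_{2N}}\frac{s(y)\,dy}{(1+|y-b|)^d}\le s(b)^{1/2}\quad\text{for all }b.\tag{4.1}$$
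In particular, $\ell$ is $1$-Lipschitz.

Let $E\in I$ and $0<\eta\le\inf s$. A superscript $0$ refers to the potential $W^0=-ms$. For any potential define, on sites,
$$K_{ab}=s_a^{1/2}G_{ab}^2s_b^{1/2}.$$
Let $P(a,b)=c^0_{ab}/\pi^0_a$ be the reference random walk on channels.

**Proposition 7.** There are $\nu=\nu(d,\kappa)\in(0,\kappa/2]$ and $\delta_0\in(0,1)$ such that the following holds for admissible $s$. In (c) and (d), $u$ is any function on channels supported over $B_N$.

(a) $|G^0_{ab}-M_{E+i0}(a-b)|\le Cs_a^\nu$ for all $a,b$.

(b) $\|K^01_{\{s\le\varepsilon\}}\|\le C\varepsilon^\nu$ for all $\varepsilon>0$.

(c) There are $\mathfrak e_a\ge0$ with $\sum_a\Gamma^0_a\mathfrak e_a\le C\mathcal E^0(u)$ such that $(u_a-u_b)^2\le\mathfrak e_a+\mathfrak e_b$ whenever $|a-b|\le\delta_0\ell_a$.

(d) $|Pu(a)|^2\le Cs_a^\nu\,\mathcal E^0(u)$ for all $a$.

*Proof.* We decrease $\nu$ as needed. For a site $o$, put $\rho_o=\ell_o^{1+\kappa/2}$ and $M^o=(H_0-z-ms_o)^{-1}$. On $B(o,20\rho_o)$ we have $s=s_o(1+O(s_o^{\kappa/2}))$.

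Let $|a-o|\le10\rho_o$. Then
$$(G^0-M^o)\delta_a=G^0\gamma^{1/2}w,\qquad w=\gamma^{-1/2}m(s-s_o)M^o\delta_a .$$
We have $\|w\|\le Cs_o^{\kappa/2}$. On $B(a,\rho_o)$ this follows from $\gamma\asymp s$ and $\gamma_o\|M^o\delta_a\|^2\le C$. Outside that ball, use $\ell_x\le C|x-a|$ and (2.1) for $M^o$, with $\gamma_o$ in place of $\eta$. The same splitting bounds $(\gamma^{1/2}-\gamma_o^{1/2})M^o\delta_a$. Since $\|\gamma^{1/2}G^0\gamma^{1/2}\|=\|Y^0\|\le1$, we obtain
$$\|\gamma^{1/2}G^0\delta_a-\gamma_o^{1/2}M^o\delta_a\|\le Cs_o^{\kappa/2}.\tag{4.2}$$
The same bound holds with $s,s_o$ in place of $\gamma,\gamma_o$. In particular,
$$\operatorname{Im}G^0_{aa}\asymp1,\qquad\sum_{|b-a|>\rho_a/2}\gamma_b|G^0_{ab}|^2\le Cs_a^\kappa .\tag{4.3}$$

(a) Take $o=a$. Then $|(G^0-M^a)_{ba}|\le\|\gamma^{1/2}G^0\delta_b\|\,\|w\|\le Cs_a^{\kappa/2}$. Now use Lemma 4(a).

(b) Choose a maximal family of sites $o\in\{s\le\varepsilon\}$ with disjoint balls $B(o,\rho_o/4)$. We can partition the sites of $\{s\le\varepsilon\}$ into sets $Q_o\subset B(o,\rho_o)$, and the balls $Q_o^*=B(o,2\rho_o)$ have bounded overlap.

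On $Q_o^*\times Q_o^*$, the symmetric matrix $K^0_{ab}-s_o(M^o_{ab})^2$ has absolute row sums at most $Cs_o^{\kappa/2}$, by (4.2). Lemma 4(c) therefore gives $\|\sum_o1_{Q_o^*}K^01_{Q_o}\|\le C\varepsilon^\nu$. The remainder has norm at most $C\varepsilon^{\kappa/2}$, by (4.3) and the Schur test with weight $s^{1/2}$.

(c) Write $\ell=\ell_o$, and let $p(x)$ be the even probability distribution proportional to $|M^o_{x0}|^2$. Lemma 4(b) gives $|\hat p(\xi)|\le C(1+\ell|\xi|)^{-\nu_0}$. Fix an even $n>(d+1)/\nu_0$. By (2.1), half the mass of $p^{*n/2}$ lies in $B_{C\ell}$. Hence
$$p^{*n}(0)=\|p^{*n/2}\|_2^2\ge c\ell^{-d},\qquad|p^{*n}(x)-p^{*n}(0)|\le|x|\int|\xi||\hat p|^n\,d\xi\le C|x|\ell^{-d-1}.$$
So $p^{*n}\ge c\ell^{-d}$ on $B_{2\delta_0\ell}$, for a small $\delta_0$.

By (4.2), the positions of the $P$-walk started within distance $\ell$ of $o$ can be coupled for $n$ steps to the $p$-walk, with error $O(s_o^{\kappa/2})$. Given the final site $y$, the final channel has law $\Gamma^0/\gamma_y$. Hence
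$$\sum_j\min\{P^n(a,j),P^n(b,j)\}\ge c\qquad\text{if }|a-b|\le\delta_0\ell_a .$$
Thus $\mathfrak e_a=C\sum_jP^n(a,j)(u_a-u_j)^2$ satisfies the pointwise inequality. Since $\pi^0\asymp\Gamma^0$ is stationary for $P$, we also have $\sum_a\pi_a^0\mathfrak e_a\le Cn^2\mathcal E^0(u)$.

(d) Normalize $\mathcal E^0(u)=1$, and let $\chi\ge0$ be a smooth bump supported in $B_1$. For $y\in\mathbb R^d$, let $\tilde u(y)$ be the mean of $u_b$ over sites $b$, with weights proportional to $\chi\big(4(b-y)/(\delta_0\ell(y))\big)$. Let $\bar{\mathfrak e}(y)$ be the plain average of $\mathfrak e_b$ over the sites of $B(y,\delta_0\ell(y)/4)$.

The normalized weights are $O(\ell^{-d})$. Their gradients are $O(\ell^{-d-1})$ and sum to zero. Hence (c) gives
$$|\nabla\tilde u|\le Cs\,\bar{\mathfrak e}^{1/2},\qquad\bar{\mathfrak e}\le Cs^{d-1}\le Cs,\qquad\int s\,\bar{\mathfrak e}\le C,\qquad\sum_a\Gamma^0_a(u_a-\tilde u(a))^2\le C.$$
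The function $\tilde u$ is Lipschitz and supported in $B_{2N}$, so
$$|\tilde u(b)|\le C\int|\nabla\tilde u(y)|\,|y-b|^{1-d}dy .$$
The region $|y-b|\le\ell_b$ contributes at most $Cs_b^{1/2}$. The rest contributes at most $Cs_b^{1/4}$, by Cauchy–Schwarz, (4.1) and $2d-2\ge d$. Writing $Pu=P(u-\tilde u)+P\tilde u$, we get
$$|Pu(a)|^2\le C\sum_b\gamma_b|G^0_{ab}|^4+C\sum_bP(a,b)s_b^{1/2}.$$
In the first sum, split at $|a-b|=s_a^{-1/(2d)}$ and use (a), Lemma 4(a) and (3.1). In the second, use (4.3). Both sums are $O(s_a^\nu)$. ∎

## 5. Revealing the potential

Keep the setting of Section 4. Fix a set $U_0$ of channels over $B_N$, and let $\mathcal G^0$ be the inverse form of $(W^0,U_0)$. Consider a state $(W,U)$ with $U\subset U_0$, and a finite set $\Omega\subset\mathbb Z^d$ containing the positions of all channels of $U$. Call the state *$\delta$-close on $\Omega$* if:

- $|G_{ab}-G^0_{ab}|\le\delta$ for $a,b\in\Omega$;
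- the restriction of $K-K^0$ to the open sites has norm at most $\delta$;
- $|\mathcal G(f)-\mathcal G^0(f)|\le\delta\,\mathcal G^0(f)$ for $f\in\mathbb R^U$.

**Proposition 8.** Let $\varepsilon$ be sufficiently small, and put
$$\theta=\varepsilon^{\nu/(100d)},\qquad\Lambda=\theta^{-1/100}.$$
Let $(W,U)$ be $\theta^2$-close on $\Omega$, with $W=W^0$ at the open sites and $2|\Omega|\le e^\Lambda$. Let $A$ be a set of open sites on which $e^{-\Lambda}\le s\le\varepsilon$. Assume that, for every bounded potential with nonpositive imaginary part that agrees with $W$ off $A$,
$$\sum_a\mu_x(a)s_a^\nu\le\theta^2\operatorname{Im}G_{xx}\qquad(x\in A).\tag{5.1}$$
Let $V_x$, $x\in A$, be independent real random variables with
$$|V_x|\le s_x^{1/4},\qquad|\mathbb EV_x|+|\mathbb EV_x^2-s_x|\le s_x^{5/4}.\tag{5.2}$$
Replace $W$ by $V$ on $A$, and $U$ by $U\setminus A$. With probability at least $1-e^{-\Lambda}$, the new state is $\theta^{1/2}$-close on $\Omega$.

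The proof occupies the rest of this section.

### Step 1. The process

From now on, $A$ is the current set of sites still to be revealed, and $U$ is the current open set. On $A$ we write $W_x=-s_xg_x$, so initially $g_x=m$.

A *step* picks $x\in A$ uniformly at random and reveals $V_x$ as in Lemma 5. A *round* that starts with $n$ sites consists of $\lceil n/2\rceil$ steps, followed by the retuning of $g$ described in Step 2. There are at most $2\Lambda$ rounds. The sum of $1/|A|$ is at most $1$ over the steps of one round, and at most $2\Lambda$ over all steps. If the process finishes, its final state is the one in the proposition.

Put
$$F_a=\sum_{b\in A}s_b|G_{ab}|^4\quad(a\in\Omega),\qquad\Delta=\max_{x\in A}|G_{xx}-g_x| .$$
A state is *good* if it is $\theta^{1/2}$-close and
$$\max_{\Omega\times\Omega}|G-G^0|\le\theta,\qquad\max_A|g-m|\le\theta,\qquad\max_\Omega F\le\theta^3 .$$
We stop at the first state that is not good.

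In a good state, $\Delta\le3\theta$ and $\Gamma\asymp\Gamma^0$ on $U$. Let $Z=s^{1/2}Gs^{1/2}$, and restrict $Z$ and $K$ to the open sites. By (3.1) and Proposition 7, for $a,b\in\Omega$,
$$|G_{ab}|\le C,\quad\operatorname{Im}G_{aa}\asymp1,\quad\sum_{x\text{ open site}}s_x|G_{ax}|^2\le C,\quad\|Z\|\le C,\quad\|K1_A\|\le2\theta^{1/2}.\tag{5.3}$$

Let $r=\varepsilon^{-1/(2d)}$. Each of $r^{-\nu}$, $\varepsilon^{\nu/2}$ and $\varepsilon^{1/4}$ is at most $\theta^{50}$. We may assume $\nu\le\nu_0$. Lemma 4(a) and Proposition 7(a) then give
$$|G_{ax}|\le2\theta\qquad(x\in A,\ a\in\Omega,\ |a-x|>r).\tag{5.4}$$
Since $\ell$ is $1$-Lipschitz, every ball $B$ of radius $r$ that meets $A$ satisfies
$$\sum_{a\in B}s_a+\sum_{a\in U\text{ over }B}\Gamma_a\le C\varepsilon^{1/2}.\tag{5.5}$$
Initially (5.4) holds with $2\theta^2$. Hence the initial state is good, with $F_a\le C\theta^4$ and $\Delta\le2\theta^2$.

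Finally, put $w=V_x+s_xg_x$ and expand $t=w-w^2G_{xx}+O(|w|^3)$. By (5.2),
$$|t|\le C\varepsilon^{1/4},\qquad\mathbb E|t|^2\le Cs_x,\qquad|\mathbb Et|\le s_x(\Delta+C\varepsilon^{1/4})\le C\theta s_x .\tag{5.6}$$
Here and in Step 3, $\mathbb E$ averages over $V_x$ only.

### Step 2. Retuning

In a good state, let $\mathcal K=(G_{xb}^2s_b)_{x,b\in A}$. By (3.1),
$$\|\mathcal K\|_{\infty\to\infty}\le\frac{\max_A\operatorname{Im}G_{xx}}{\min_A\operatorname{Im}g_b}\le1+C\theta .$$
Also $\mathcal K=s^{-1/2}1_AK1_As^{1/2}$. By (5.3) and the bounds on $|A|$ and $s$, this gives $\|\mathcal K^j\|_{\infty\to\infty}\le e^\Lambda2^{-j}$. Using the first bound for $j\le2\Lambda$ and the second for larger $j$, we find
$$\|(1-\mathcal K)^{-1}\|_{\infty\to\infty}\le C\Lambda .$$

Retuning replaces $g$ by $g+p$, where $p=(1-\mathcal K)^{-1}(G_{xx}-g_x)_{x\in A}$. Put $\zeta=\|p\|_\infty\le C\Lambda\Delta$. Lemma 6 has three consequences.

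- The entry $G_{xx}$ changes by $(\mathcal Kp)_x+O(\zeta^2)$. So the new value of $\Delta$ is $O(\zeta^2)$.
- The entries of $G$ on $\Omega$ change by $O(\zeta)$, and $\mathcal G$ changes by $O(\zeta)\mathcal G^0$. The matrix $K$ changes by $O(\zeta)$ in norm, by the Schur test and the bound $\sum_bs_b|(G'_{ab})^2-G_{ab}^2|\le C\zeta$ over open sites.
- The quantity $F_a^{1/4}$ changes by at most $(\sum_{b\in A}s_b|G'_{ab}-G_{ab}|^4)^{1/4}\le C\zeta$. Since $\zeta\le\theta^{3/4}$, $F_a$ changes by $O(\zeta\theta^{9/4})$.

### Step 3. The effect of one step

For each tracked quantity we exhibit a scalar or matrix increment $X=X(x,V_x)$ and a number $b_*$ such that, in a good state,
$$\|X\|\le b_*,\qquad\Big\|\sum_{x\in A}\mathbb EX^*X\Big\|+\Big\|\sum_{x\in A}\mathbb EXX^*\Big\|\le b_*^2.\tag{5.7}$$
We also bound the drift $\sum_{x\in A}\mathbb EX$. The results are as follows.

| Quantity | $b_*$ | Drift |
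|---|---|---|
| $G_{ab}$ | $C\theta^{3/2}$ | $O(\Delta+\varepsilon^{1/4})$ |
| $K$ | $C\theta$ | $O(\theta)$ |
| $\mathcal G$, relative to $\mathcal G^0$ | $C\theta$ | $O(\theta)$ |
| an upper bound for $F_a$ | $C\theta^{7/2}$ | $O(\theta^{7/2})$ |

In each case $\|X\|\le C|t|$, which gives the first inequality in (5.7). Sums over $x$ run over $A$.

**(i) Entries.** Here $X=-tG_{ax}G_{xb}$. Cauchy–Schwarz gives $\sum_x\mathbb E|X|^2\le C(F_aF_b)^{1/2}\le C\theta^3$. The drift bound follows from (5.3) and (5.6).

**(ii) The matrix $K$.** Let $\varphi_x=\operatorname{diag}(G_{ax})_a$ and $k_x=s_x^{-1/2}K\delta_x$. By (3.3), the increment on the remaining open sites is the restriction of the symmetric matrix
$$X=-2t\,\varphi_xZ\varphi_x+t^2k_xk_x^\top .$$
We extend $X$ by zero to all initially open sites.

We have $\|\varphi_xZ\|\le C\theta$. For the rows farther than $r$ from $x$, this follows from (5.4). The other rows have Hilbert–Schmidt norm $O(\varepsilon^{1/4})$, by (5.5). Moreover, (5.3) gives
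$$\|k_x\|\le C,\qquad\sum_xs_x\|\varphi_xv\|^2\le C\|v\|^2,\qquad\sum_xs_x|k_x^\top v|^2\le4\theta\|v\|^2 .$$
With (5.6), these bounds give $\sum_x\mathbb E\|Xv\|^2\le C\theta^2\|v\|^2$. By Cauchy–Schwarz they also give $\|\sum_x\mathbb EX\|\le C\theta$.

**(iii) The inverse form.** For $v\in\mathbb R^U$, let $v^{\rm ext}\in\mathbb R^{U_0}$ be its extension of least $\mathcal E^0$-energy. The form $v\mapsto\mathcal E^0(v^{\rm ext})$ is the inverse of $\mathcal G^0|_{\mathbb R^U}$. Closeness therefore gives
$$\mathcal E^0(v^{\rm ext})=(1+O(\theta^{1/2}))\,\mathcal E(v).\tag{5.8}$$

Let $\mathcal E(v)\le1$. On $U$ write $v=v^\sharp+v^\flat$, where $v^\flat=Pv^{\rm ext}$. Jensen's inequality and Proposition 7(d) give
$$\sum_{a\in U}\Gamma_a|v^\sharp_a|^2\le C,\qquad|v^\flat_a|^2\le Cs_a^\nu .$$
Let $\mathcal N_x$ be the set of open channels within distance $r$ of $x$. By (5.1) and (5.3)–(5.5),
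$$\sum_{a\notin\mathcal N_x}\mu_x(a)v_a^2\le C\theta^2,\qquad\sum_{a\in\mathcal N_x}\mu_x(a)v_a^2\le C,\qquad\mu_x(\mathcal N_x)\le C\varepsilon^{1/2}.$$
The total mass of $\mu_x$ off $x$ is of order one, so $|\bar v_x|\le C\theta$. Consequently,
$$\|\psi_x(v)\|\le C,\qquad\|1_{\mathcal N_x^c}\psi_x(v)\|\le C\theta .$$
In particular, $\|T\|\le C|t|$.

Next, $\|1_{\mathcal N_x}Y^*\|_{HS}^2=\sum_{a\in\mathcal N_x}\pi_a\le C\varepsilon^{1/2}$. In the definition of $T$, split $\psi_x(v)$ into its parts on and off $\mathcal N_x$, and use $S^*=1-2iY^*$ on the first part. This gives
$$\mathcal E(Tu)^{1/2}\le C|t|\big(\theta\|\psi_x(u)\|+\|1_{\mathcal N_x}\psi_x(u)\|\big).$$
To sum the last term, note that $\sum_x\Gamma_x(u_x-\bar u_x)^2\le C\mathcal E(u)$ by Jensen's inequality. Applying Proposition 7(c) to $u^{\rm ext}$ and using (5.5), we get
$$\sum_x\Gamma_x\|1_{\mathcal N_x}\psi_x(u)\|^2\le C\sum_x\sum_{a\in\mathcal N_x}\Gamma_x\Gamma_a\big(\mathfrak e_a+\mathfrak e_x+(u_x-\bar u_x)^2\big)\le C\varepsilon^{1/2}\mathcal E(u).$$
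We also have $|\mathbb E\,\mathcal E(u,Tu)|\le|\mathbb Et|\,\|\psi_x(u)\|^2$. Combining these bounds with (3.2) and (5.6) yields
$$\sum_x\mathbb ET^2\le C\theta^2,\qquad\Big\|\sum_x\mathbb ET\Big\|\le C\theta.\tag{5.9}$$

To add the increments we need a fixed space. Let $\mathfrak h$ be the space of functions on the initially open channels, with norm $(\mathcal G^0)^{1/2}$. Let $\Pi$ be the orthogonal projection of $\mathfrak h$ onto the current $\mathbb R^U$. The map $Bf=u_{\Pi f}$ from $\mathfrak h$ to $(\mathbb R^U,\mathcal E)$ does not depend on $x$, and $\|B\|^2\le2$.

By Lemma 5, $\mathcal G'-\mathcal G$ is the restriction to $\mathbb R^{U\setminus x}$ of the quadratic form of
$$X=B^*\big((1+T)^{-1}-1\big)B .$$
The middle factor lies between $-T$ and $-T+2T^2$, and its square is at most $4T^2$. So (5.9) gives the third row of the table.

**(iv) Fourth moments.** Fix $a\in\Omega$ and put
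$$\Phi_x=\sum_{b\in A\setminus x}s_b|G_{ab}|^2\,\overline{G_{ab}}\,G_{bx},\qquad Q_x=\sum_{b\in A}s_b|G_{ab}|^2|G_{bx}|^2 .$$
Both are $O(1)$. Expanding the fourth power of (3.3) gives
$$F_a'-F_a\le X:=-4\operatorname{Re}(tG_{ax}\Phi_x)+C|t|^2|G_{ax}|^2(Q_x+\varepsilon^{1/2}).$$
The matrix $Z$ minus its diagonal has bounded norm. Hence, by (5.4) and (5.5),
$$\sum_xs_x|\Phi_x|^2\le C\sum_{b\in A}s_b|G_{ab}|^6\le C\theta^5 .$$
Splitting at distance $r$ once more gives $\sum_x\mathbb EX^2\le C\theta^7$. By (5.6) and Cauchy–Schwarz, the drift is at most
$$C\theta^{7/2}+C\sum_{x,b}c_{xb}u_xu_b,\qquad u_b=1_A(b)|G_{ab}|^2 .$$

It remains to bound the last sum. Put $f=\pi u$ and $q=\sum_b\pi_bu_b^2$. Then $q\le C\theta^3$ and $\|f\|_1\le C$. By the definition of $\mathcal G$,
$$q+\sum_{x,b}c_{xb}u_xu_b=2\langle f,u\rangle-\mathcal E(u)\le\mathcal G(f)\le(1+\theta^{1/2})\mathcal G^0(f).$$
The maximizer $v$ for $\mathcal G^0(f)$ satisfies $\pi^0(v-Pv)=f$ on $U_0$ and $\mathcal E^0(v)=\mathcal G^0(f)$. On $A$ we have $\pi/\pi^0=1+O(\theta)$. So Proposition 7(d) gives
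$$\mathcal G^0(f)=\sum_bf_b^2/\pi_b^0+\langle f,Pv\rangle\le(1+C\theta)q+C\varepsilon^{\nu/2}\mathcal G^0(f)^{1/2}.$$
Hence $\mathcal G^0(f)\le(1+C\theta)q+C\varepsilon^{\nu/2}$, and therefore $\sum c_{xb}u_xu_b\le C\theta^{7/2}$.

### Step 4. The process never stops early

We use the matrix Freedman inequality [Tr]. It concerns a martingale of $n\times n$ matrices, starting at $0$, whose increments have norm at most $R$ and whose two predictable quadratic variations have norm at most $v$. The probability that its norm ever reaches $y$ is at most
$$2n\exp\Big(-\frac{y^2/2}{v+Ry/3}\Big).$$

Set all increments to zero after stopping. The conditional mean of $X$ is the drift divided by $|A|$. By (5.7), the centred partial sums satisfy the hypotheses with $R=2b_*$, $v=2\Lambda b_*^2$ and $n\le e^\Lambda$. There are at most $3e^{2\Lambda}$ tracked quantities. So, with probability at least $1-e^{-\Lambda}$, every centred partial sum has norm at most $C\Lambda b_*$.

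On this event we show by induction that every state is good and that every round starts with $\Delta\le2\theta^2$. Index the steps of the current round by $j$. The first row of the table gives
$$\Delta_j\le2\theta^2+C\Lambda\theta^{3/2}+C\sum_{i<j}\Delta_i/|A_i| .$$
Since $\sum_i1/|A_i|\le1$, Gronwall's inequality gives $\Delta_j\le C\Lambda\theta^{3/2}$. The retuning at the end of the round therefore has $\zeta\le C\Lambda^2\theta^{3/2}$, and it leaves $\Delta\le C\zeta^2\le\theta^2$.

Now add the initial errors, the martingales, the drifts and at most $2\Lambda$ retunings. The next state satisfies
$$|G_{ab}-G^0_{ab}|,\ |g_x-m|\le\theta^2+C\Lambda^3\theta^{3/2},\qquad F_a\le C\theta^4+C\Lambda\theta^{7/2}+C\Lambda^3\theta^{15/4}.$$
The errors in $K$ and in $\mathcal G$ are at most $\theta^2+C\Lambda\theta+C\Lambda^3\theta^{3/2}$. Since $\Lambda=\theta^{-1/100}$, the next state is good when $\varepsilon$ is small. This proves Proposition 8. ∎

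## 6. Proofs of the theorems

In both applications we take
$$V_x=s_x^{1/2}\,\omega_x\,1\{|\omega_x|\le s_x^{-1/4}\}.$$
By the exponential moment, (5.2) holds when $s_x$ is small.

### Proof of Theorem 1

In the power case, choose $\kappa$ with $2\alpha(1+\kappa)<1$. In the logarithmic case, take $\kappa=1$ and $\beta_d=2\cdot10^4d/\nu(d,1)$.

For a large $R_0$, put $\varepsilon_k=\sigma(R_0)^{2\cdot4^k}$, and define $R_k$ by $\sigma(R_k)^2=\varepsilon_k$. Let $\theta_k,\Lambda_k$ correspond to $\varepsilon_k$. Fix $E\in I$ and $n\ge1$, and set
$$N=R_n,\qquad\eta=\varepsilon_n,\qquad s(y)=\sigma\big(\min\{N,\max\{R_0,|y|\}\}\big)^2 .$$
All largeness conditions on $R_0$ below are independent of $E$ and $n$.

**Admissibility.** The derivative of $\sigma^{-2-2\kappa}$ tends to zero. Hence $\ell^{1+\kappa}$ is $1$-Lipschitz and $R_k\varepsilon_k\ge\varepsilon_k^{-\kappa}$. In particular, $\ell\le N$.

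For (4.1), write $s(b)=\sigma(R)^2$ and split the integral at $|y|=R/2$ and $|y|=2R$. It is at most
$$CR^{-d}\int_{B_{R/2}}\sigma(|y|)^2dy+C\sigma(R)^2\log R+C\int_R^\infty\sigma(t)^2\frac{dt}t\le C\sigma(R)^2\log R\le\sigma(R).$$

**Revealing from the outside in.** Let $U_0$ consist of the channels $(x,1)$ with $x\in B_N$, and start from $(W^0,U_0)$. For $k=n-1,\dots,0$, apply Proposition 8 conditionally on the potential already revealed, with
$$\varepsilon=\varepsilon_k,\qquad\Omega=U=B_{R_{k+1}},\qquad A=B_{R_{k+1}}\setminus B_{R_k}.$$
For $k=0$, take $A=B_{R_1}$ instead.

Since $\theta_{k+1}^{1/2}=\theta_k^2$, each stage supplies the closeness needed by the next. The size conditions hold because $s\ge\varepsilon_k^4$ on $A$ and $\log R_{k+1}=o(\Lambda_k)$. Indeed, $\log R_{k+1}$ is $O(\log(1/\varepsilon_k))$ in the power case and $O(\varepsilon_k^{-2/\beta})$ in the logarithmic case.

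It remains to check (5.1). For $k=0$ it follows from $s\le\varepsilon_0$. For $k\ge1$, the inner ball still absorbs: $\gamma\ge c\varepsilon_k$ on $B_{R_k}$. Let $\chi\ge0$ be $C/R_k$-Lipschitz, equal to $1$ on $B_{R_k/2}$, and zero outside $B_{R_k-2}$. For $x\in A$, put $\phi=G\delta_x$. Taking the imaginary part of $\langle\chi\phi,(H_0+W-z)\phi\rangle=0$ gives
$$\sum_a\chi_a\gamma_a|\phi_a|^2\le\frac C{R_k}\sum_{a\in B_{R_k}}|\phi_a|^2\le\frac{C\operatorname{Im}G_{xx}}{R_k\varepsilon_k}\le C\varepsilon_k^\kappa\operatorname{Im}G_{xx}.$$
Outside $B_{R_k/2}$ we have $s\le C\varepsilon_k$. So the left side of (5.1) is at most $C(\varepsilon_k^\kappa+\varepsilon_k^\nu)\operatorname{Im}G_{xx}$, as required.

Thus, with probability at least $1-\delta$, where $\delta=\sum_{k\ge0}e^{-\Lambda_k}$, the final state is $\theta_0^{1/2}$-close on $B_{R_1}$.

**Passing to the real axis.** Let $\tilde H=H_0+\tilde V$, where $\tilde V$ is the truncated potential above with variance profile $\sigma(\max\{R_0,|x|\})^2$. It does not depend on $n$, and it agrees with the final potential on $B_N$. By Borel–Cantelli, $H-\tilde H$ almost surely has finite rank. Hence both operators have essential spectrum $[-2d,2d]$. By the Kato–Rosenblum theorem, their a.c. parts are unitarily equivalent.

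Fix an integer $j\geq1$. By Lemma 4(a), there is a set $X$ of $j$ widely separated sites such that, as matrices,
$$\big(\operatorname{Im}M_{E+i0}(a-b)\big)_{a,b\in X}\ge\tfrac12\operatorname{Im}m\qquad(E\in I).$$
Take $R_0$ large. We combine closeness, Proposition 7(a) and (2.2), noting that $\eta N\ge\eta^{-\kappa}$. For every large $n$, with probability at least $1-\delta$,
$$1_X\operatorname{Im}(\tilde H-E-i\varepsilon_n)^{-1}1_X\ge\tfrac14(\operatorname{Im}m)\,1_X .$$
So, with probability at least $1-\delta$, this holds for infinitely many $n$.

For almost every $E$, the left side converges to $\pi$ times the density of the matrix spectral measure of $\tilde H$ on $X$. Almost everywhere, the rank of this density is at most the a.c. multiplicity. By Fubini's theorem, the set of $E\in I$ at which $H$ has a.c. multiplicity less than $j$ has expected measure at most $\delta|I|$.

Let $R_0\to\infty$, so that $\delta\to0$. The integer $j$ was arbitrary, and countably many intervals $I$ cover $[-2d,2d]$ up to a finite set. This proves the first assertion.

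**Purity.** We use a theorem of Jakšić and Last [JL, Corollaries 1.1.1 and 1.1.3]. For a Schrödinger operator on $\mathbb Z^d$ with independent, absolutely continuous potentials, the a.c. spectrum has a nonrandom essential support. Moreover, the singular part vanishes almost surely on each fixed representative of this support. We have just shown that $[-2d,2d]$ is such a representative. ∎

### Proof of Theorem 2

Take $\kappa=1$, $s\equiv\varepsilon=\lambda^2$, $c_0=\nu/(10^4d)$ and $N=L^{10}$. Then $\Lambda=\lambda^{-2c_0}$ and $\theta^{1/2}=\lambda^{100c_0}$. The profile is admissible because $C\lambda^2\log N\le\lambda$.

Let $U_0$ consist of both channels over every site of $B_N$, and take $A=\Omega=B_N$. Condition (5.1) is trivial. For fixed $z$, Proposition 8 gives a $\theta^{1/2}$-close final state with probability at least $1-e^{-\Lambda}$. Moreover, $V=\lambda\omega$ on $B_N$ except with probability $CN^de^{-c\lambda^{-1/2}}$.

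By (2.2) and Proposition 7(a), the required estimate holds at $z$ with error $C\theta^{1/2}$. The resolvent is $L^2$-Lipschitz in $z$ for $\operatorname{Im}z\ge1/L$. A union bound over a net of mesh $L^{-3}$, together with Lemma 4(a), gives uniformity. Finally, a normalized eigenfunction with eigenvalue $E$ satisfies $|\psi(x)|^2\le\eta\operatorname{Im}G_{xx}(E+i\eta)$. Take $\eta=1/L$. ∎

### Proof of Theorem 3

Keep the preceding setting. The open channels of the final state are $(x,0)$, $x\in B_N$. We compute both sides of (5.8) for $u_x=e^{i\xi\cdot x}1_{B_N}(x)$, extending the forms to complex functions.

Put $\Gamma=\lambda^2\operatorname{Im}m$, $\gamma=\Gamma+\eta$ and $m_1=\operatorname{Im}G^0_{00}$. Let $p(x)=\gamma|G^0_{0x}|^2/m_1$. For a function equal to $u$ on the channels $(x,0)$ and to $v$ on the channels $(x,1)$, the reference energy is
$$m_1\int\Big(\eta|\hat u|^2+\Gamma|\hat v|^2-\frac{\hat p}\gamma\,|\eta\hat u+\Gamma\hat v|^2\Big)\frac{dk}{(2\pi)^d}.$$
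The integrand is minimized at $\hat v=\Psi\hat u$, where
$$\Psi=\frac{\eta\hat p}{\eta+\Gamma(1-\hat p)}.$$
The minimum is $\eta(1-\Psi)|\hat u|^2$. This bounds $\mathcal E^0(u^{\rm ext})$ from below. The trial function $v=\Psi(\xi)u$, which is supported in $B_N$, bounds it from above.

We have $|\Psi|\le1$. By (2.1), $|\nabla\hat p|\le C/\gamma$ and $|\nabla\Psi|\le C/\eta$. Under the probability measure proportional to $|\hat u|^2$, the mean distance to $\xi$ is $O(N^{-1/2})$. The two bounds therefore give
$$\mathcal E^0(u^{\rm ext})=m_1\eta|B_N|\big(1-\Psi(\xi)+O(LN^{-1/2})\big).$$

In the final state, on the other hand,
$$\mathcal E(u)=\eta\sum_{x\in B_N}\operatorname{Im}G_{xx}-\eta^2\sum_{x,y\in B_N}|G_{xy}|^2e^{i\xi\cdot(y-x)}.$$
By (5.8) and closeness,
$$\frac\eta{|B_N|}\sum_{x,y\in B_N}|G_{xy}|^2e^{i\xi\cdot(y-x)}=\Psi(\xi)\operatorname{Im}m+O(\theta^{1/2}).$$

We always have $\eta\sum_y|G_{xy}|^2\le L$. Hence the sites $x$ within $N^{1/2}$ of the boundary contribute $o(1)$, and so does the exceptional event when we take expectations. For the other sites $x$, (2.1) and (2.2) allow us to sum over all $y$ and to replace $G$ by the resolvent of $H_0+\lambda\omega$. Translation invariance then gives, uniformly in $\xi$,
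$$\eta\sum_xe^{i\xi\cdot x}\,\mathbb E|G_{0x}(E+i\eta)|^2=\Psi(\xi)\operatorname{Im}m+o(1).$$

By Plancherel's theorem and the coarea formula,
$$\sum_xp(x)x_1^2=\frac\gamma{m_1}\int\frac{|\partial_1h|^2}{|h-z-m\lambda^2|^4}\,\frac{dk}{(2\pi)^d}=(1+o(1))\,\frac{\pi\int|\partial_1h|^2dS_E}{2\gamma^2\operatorname{Im}m}.$$
By (2.1), $\sum_xp(x)|x|^4\le C\gamma^{-4}$.

Now take $\xi=\lambda\sqrt\eta\,\zeta$. Then $|\xi|/\gamma\to0$ and $\gamma/\Gamma\to1$. Taylor expansion and lattice symmetry give $\hat p(\xi)\to1$ and $\Gamma(1-\hat p(\xi))/\eta\to D|\zeta|^2$. Therefore $\Psi(\xi)\to(1+D|\zeta|^2)^{-1}$. ∎
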